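# Dysonian dynamics of non-Hermitian band matrices: Ginibre statistics in dimension $d\ge3$, uniformly in the volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider complex Gaussian block band matrices with $W$ orbitals per site on a torus of side $L$ in dimension $d\ge 3$. We prove that the local eigenvalue statistics converge to those of the Ginibre ensemble as $W\to\infty$, with no upper bound on $L$. For a vanishing initial matrix this holds at the centre of the spectrum. For matrix Brownian motion started from an i.i.d. diagonal matrix it holds throughout the spectrum, at times $1/\log W\ll t\ll1$. The variance profile may decay faster than any power. The main step is a long-range order theorem for null spaces, proved by moving a row of the matrix along a random lattice path.

## I. Introduction

When the entries of a Hermitian matrix diffuse, its eigenvalues feel an explicit repulsive force [1]. For a complex matrix there is no such force. Bourgade and Dubach [2] and Grela and Warchoł [3] showed that the eigenvalues are driftless, with covariance given by the overlap matrix of Chalker and Mehlig [4]. Ref. [3] also derived the motion of the eigenvectors, and an exact identity between the spectral density and the overlaps. In this dynamics the level repulsion of the Ginibre ensemble [5] is thus produced by the eigenvectors. We ask whether it survives when the noise is local in space, so that eigenvectors are free to localize.

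For mean-field noise, Ginibre statistics are known for i.i.d. entries [6] and for Gaussian matrices with a source [7, 8]. For band matrices in one dimension, M. and T. Shcherbina [9] found a transition in the correlations of characteristic polynomials. Han [10], in the work closest to ours, recently established the transition for the eigenvalues themselves. On a ring of $L$ blocks of size $W$ the statistics are Ginibre for $L\ll W$, and Poisson when $L$ exceeds $W$ by a polylogarithmic factor. In three dimensions, numerical studies [11, 12] predict a metallic phase whose Ginibre statistics persist however large the system is. We know of no published proof of such a statement.

The Hermitian theory is further advanced. Band matrices in $d\ge3$ are understood when the width is a power of the size [13], and absolutely continuous spectrum at fixed weak disorder has been reported for the Anderson model [14]. Yang and Yin [15] obtain GOE statistics when the disorder is a negative power of $L$, and announce an extension to fixed disorder. These works rest on resolvent flows, which we do not use.

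Here we prove Ginibre statistics in $d\ge3$ with $W$ growing arbitrarily slowly compared with $L$. We write the law of a null vector as a product of closed positive forms, following the theory of random zeros [16, 17]. Related Kac–Rice formulas for eigenpairs appear in [10, 18]. We then show that this law barely depends on which row was removed. The mechanism is the one by which Peres and Sly [19] hide a deleted point in a perturbed lattice. It uses unpredictable paths [20, 21], much as in [22, 23]. Our lattice is not perturbed. The new observation is that the required randomness can be introduced in the forms without changing the matrix.

Section II states the results, and Section III proves long-range order. Section IV derives Ginibre statistics from a condition on the motion of a null space, and Section V verifies that condition. Three calculations are placed in appendices.

## II. Stochastic evolution of non-Hermitian band matrices

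Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $d,L\ge3$ and graph distance $|x-y|$. Every site carries $W$ indices. We write $[k]$ for the site of the index $k$, and $N=WL^d$. Fix $A\ge1$ and $0<\kappa\le1$ with $\kappa<d/2-1$. The variance profile is a symmetric matrix $s$ with positive entries such that

$$\sum_y s_{xy}=1,\qquad s_{xx}\ge 1/A,\qquad s_{xu}\le e^{A|x-y|^\kappa}s_{yu}.\tag{1}$$

Examples are $s_{xy}\propto e^{-|x-y|^\kappa}$ and $s_{xy}\propto(1+|x-y|)^{-a}$ for any $a>d$. Exponential decay is allowed for $d\ge5$.

The entries of $X$ perform independent complex Brownian motions with this profile, starting from a diagonal matrix $D$. At time $t$,

$$X=D+\sqrt t\,H,\qquad \mathbb E|H_{kl}|^2=s_{[k][l]}/W,\tag{2}$$

where the $H_{kl}$ are independent centred circular Gaussians, independent of $D$. From the eigenvalues $\lambda_i$ of $X$ we form

$$\mathcal P(z_0,\rho)=\sum_i\delta_{\sqrt{\rho N}(\lambda_i-z_0)}.\tag{3}$$

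Let $\mathrm{Gin}$ be the determinantal process with kernel $\pi^{-1}\exp(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$.

**Theorem 1 (Ginibre case).** *Let $D=0$ and $t=1$. If $W\to\infty$ and $L\to\infty$, with no relation between them, then $\mathcal P(0,1)$ converges in law to $\mathrm{Gin}$.*

**Theorem 2 (random source).** *Let the $D_k$ be i.i.d. with a bounded, almost everywhere continuous density $p$ on $\mathbb C$. Let $W\to\infty$, $t\to0$ and $t\log W\to\infty$, with $L$ arbitrary. Then for every continuous, compactly supported $f\ge0$,*

$$\int p(z_0)\,\Big|\mathbb E\,e^{-\langle f,\,\mathcal P(z_0,\pi p(z_0))\rangle}-\mathbb E\,e^{-\langle f,\,\mathrm{Gin}\rangle}\Big|\,d^2z_0\longrightarrow0 .$$

In particular, one may take $L\to\infty$ first. At a large fixed $W$, every thermodynamic limit of the local statistics is close to $\mathrm{Gin}$. The time $1/\log W$ is the scale of the transition predicted for a single block [24].

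We prove the two theorems together. In the Ginibre case put $z_0=0$ and $\rho=1$. In the source case fix a continuity point $z_0$ with $p(z_0)>0$, and put $\rho=\pi p(z_0)$. Throughout, $z=z_0+O(N^{-1/2})$ and $W$ is large. Constants never depend on $L$ or $W$.

Define the Hermitian forms $h_x(\psi)=W^{-1}\sum_l s_{x[l]}|\psi_l|^2$. By (1),

$$\sum_{[k]=x}|\psi_k|^2\le AW\,h_x(\psi),\qquad |\log (h_y/h_x)|\le A|x-y|^\kappa.\tag{4}$$

The rows of $X-z$ are the independent linear functionals

$$Y_k=\sqrt t\,g_k+r_ke_k,\qquad r_k=D_k-z,\qquad e_k(\psi)=\psi_k,\tag{5}$$

where $g_k$ is centred Gaussian with $\mathbb E|g_k(\psi)|^2=h_{[k]}(\psi)$. We call such a $g_k$ a *Gaussian row at the site $[k]$*.

For a set $\mathcal J$ of indices, let $V_{\mathcal J}$ be the common null space of the rows $Y_k$ with $k\notin\mathcal J$. Almost surely it has dimension $|\mathcal J|$. Finally, let $K=\lceil\log^5W\rceil$.

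## III. Long-range order of null spaces

The following statement says that all sites, however distant, induce nearly the same geometry on a null space.

**Proposition 3.** *Let $2\le|\mathcal J|\le K+2$ and $x,y\in\Lambda$. With probability at least $1-W^{-1/10}$, the ratio $h_y/h_x$ is constant on $V_{\mathcal J}\setminus\{0\}$ up to a factor $1+W^{-1/20}$.*

When this happens we say that $x$ and $y$ *agree* on $V_{\mathcal J}$.

### A. The law of a null vector

Let $\mathbf P$ be the projective space of $\mathbb C^N$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. A *unit form* of degree $j$ is a smooth closed $(j,j)$-form that lies in the $j$-th power of the hyperplane class and is at each point a product of nonnegative $(1,1)$-forms. Products of unit forms are unit forms. Every unit form of degree $N-1$ is a probability measure.

The basic example is $\alpha_x=dd^c\log h_x$. Its value at $\psi$ in the direction $\phi$ is proportional to $\min_c h_x(\phi-c\psi)/h_x(\psi)$. Hence

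$$\alpha_y\le e^{2A}\alpha_x\qquad\text{for neighbouring }x,y.\tag{6}$$

Let $U$ be the logarithm of a standard exponential variable. Given $r_k$, Jensen's formula gives

$$\mathbb E\log|Y_k(\psi)|^2=\log h_{[k]}(\psi)+\mathbb E\Big(\log\frac{|r_k\psi_k|^2}{t\,h_{[k]}(\psi)}-U\Big)_+ +\text{const}.\tag{7}$$

The left side is smooth and plurisubharmonic for $\psi\neq0$, and its $dd^c$ is a unit form $\omega_k$. A Gaussian row at $x$ has the form $\alpha_x$.

By the Poincaré–Lelong formula, $dd^c\log|Y|^2$ is integration over $\ker Y$. Apply this to one row at a time, on the null space of the preceding rows. For independent rows with forms $\omega_1,\dots,\omega_j$ and common null space $V$, we obtain

$$\mathbb E\int_{\mathbf P(V)}\varphi=\int_{\mathbf P}\varphi\wedge\omega_1\wedge\dots\wedge\omega_j\tag{8}$$

for every smooth form $\varphi$ of complementary degree. For $j=N-1$, the product is the law of the null vector.

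In the Ginibre case, differentiate (7) in a direction $\phi$ that is orthogonal to $\psi$ for $h=h_{[k]}$. The ratio of $\omega_k$ to $\alpha_{[k]}$ is $e^{-|z\psi_k|^2/h(\psi)}\big(1+|z\phi_k|^2/h(\phi)\big)$. Since $W|z|^2\to0$, Eq. (4) gives

$$(1-o(1))\,\alpha_{[k]}\le\omega_k\le(1+o(1))\,\alpha_{[k]}\qquad\text{(Ginibre case)}.\tag{9}$$

### B. Extracting Gaussian rows

Let $T$ be the product of the $\omega_k$, $k\notin\mathcal J$, and of any $|\mathcal J|-2$ forms $\alpha_x$, averaged over $D$. It has degree $N-2$. Put $n=\lfloor\sqrt W\rfloor$ and $q=1-W^{-10}$.

**Lemma 4.** *There is a random environment, in which sites are declared good independently with probabilities at least $q$, such that*

$$T=\mathbb E\,T_0,\qquad T_0=\Theta\wedge\prod_{x\ \mathrm{good}}\alpha_x^n,\tag{10}$$

*where $\Theta$ is a unit form depending on the environment.*

*Proof.* A smooth partition of unity writes the law of $U$ as a mixture, over a random integer $J$, of smooth densities supported in $[J,J+2]$. The environment consists of $D$ and independent copies $J_k$ of $J$. Conditioning (7) on $J_k$ writes $\omega_k$, off a hyperplane, as the mean of unit forms $\alpha_{[k]}+\beta_k$. Each $\beta_k$ is smooth and exact, and it vanishes unless

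$$|\psi_k|^2/h_{[k]}(\psi)\ge\tau_k:=\min\big(te^{J_k}/|r_k|^2,\sqrt W\big).$$

Let $B_x$ be the set of indices at $x$ outside $\mathcal J$. Call $x$ good if $\sum_{B_x}\tau_k>(A+1)W$. We have $\mathbb E\tau_k\ge c\sqrt W$ in the Ginibre case and $\mathbb E\tau_k\ge ct\log W$ in the source case. Both diverge. The $\tau_k$ are independent and lie in $[0,\sqrt W]$, so by Chernoff's bound $x$ is bad with probability at most $e^{-c\sqrt W}$.

Let $x$ be good. At every $\psi$, at least $n$ of the forms $\beta_k$, $k\in B_x$, vanish, since otherwise (4) would fail. Therefore

$$\prod_{k\in B_x}(\alpha_x+\beta_k)=\alpha_x^n\wedge\Theta_x,\qquad \Theta_x=\sum_{I\subset B_x,\ |I|\le|B_x|-n}\alpha_x^{|B_x|-n-|I|}\prod_{k\in I}\beta_k .$$

The form $\Theta_x$ is closed and lies in the required class. At each point it equals the product of the $\alpha_x+\beta_k$ that remain after omitting $n$ indices with $\beta_k=0$. So it is a unit form. ∎

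### C. Moving a row

Write $F_{xy}=\log(h_y/h_x)$, a smooth function on $\mathbf P$.

**Lemma 5.** *For all $x,y$, and all continuous $f$ on $\mathbf P$ with $0\le f\le AW$,*

$$\int\tfrac i{2\pi}\,\partial F_{xy}\wedge\bar\partial F_{xy}\wedge T\le CW^{-1/4},\tag{11}$$

$$\int f\,\alpha_y\wedge T\le\int f\,\alpha_x\wedge T+CW^{-1/4}\Big(1+\int f^2\,\alpha_x\wedge T\Big).\tag{12}$$

*Proof.* Assume $x\ne y$.

*Step 1: hidden displacements.* At each site $u$, make $n$ independent uniform choices of a neighbour $v$ and a sign. If $u$ is good, replace its $n$ factors $\alpha_u$ in (10) by the corresponding forms $\alpha_u\pm e^{-2A}(\alpha_v-\alpha_u)$. These are unit forms by (6). Call the result $T_*$, and write $\mathbb E_*$ for the average over the choices.

Let $\xi_{uv}$ be $2de^{2A}/n$ times the sum of the signs of the choices at $u$ that point to $v$. Then

$$\mathbb E_*\xi_{uv}=0,\qquad \mathbb E_*\xi_{uv}\xi_{uv'}=\delta_{vv'}C_0/n,\qquad C_0=2de^{4A}.$$

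Averaging the product of the $n$ forms at $u$ gives $\alpha_u^n$. Averaging it with the weight $1+\xi_{uv}$ gives $\alpha_v\wedge\alpha_u^{n-1}$.

Call $u$ the *tail* of the directed edge $uv$. For a self-avoiding path from $x$ to $x'$ whose tails are all good, these replacements telescope:

$$\mathbb E_*\Big[\prod_{e\in\text{path}}(1+\xi_e)\ \alpha_x\wedge T_*\Big]=\alpha_{x'}\wedge T_0.\tag{13}$$

Note that $\alpha_x\wedge T_*$ is a probability measure for every value of the choices.

*Step 2: a random path.* Appendix A constructs a random self-avoiding path $\gamma$ from $x$ to $y$, made of $m$ pieces of bounded length. The $j$-th piece ends at $\gamma(j)$. Its tails lie in the $j$-th of a fixed family of parallel hyperplanes.

Take two independent copies of $\gamma$. Translate them by independent uniform vectors in $\{0,\dots,\ell-1\}^{d-1}$, parallel to the hyperplanes, where $1\le\ell\le L$. Let $\mathcal N$ be the number of common tails and $\langle j\rangle=\min(j,m+1-j)$. For every $\delta>0$ there is $\lambda>1$ such that

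$$\mathbb E\big[\lambda^{\mathcal N};\ \text{the $j$-th pieces share a tail}\big]\le C\max(\ell,\langle j\rangle)^{1-d+\delta}.\tag{14}$$

We fix $\delta$ with $2\kappa+\delta<d-2$.

Let $G_\gamma$ be the product of $\mathbf 1_{u\text{ good}}/\mathbb P(u\text{ good})$ over the tails of $\gamma$. Define

$$Z_j=\mathbb E_\gamma\Big[G_\gamma\prod_{e\in\text{first }j\text{ pieces}}(1+\xi_e)\Big],\qquad G=Z_0 .$$

If $I_j$ counts the common edges in the first $j$ pieces of two independent copies, then for $i<j$

$$\mathbb E(Z_j-Z_i)^2\le\mathbb E\Big[q^{-\mathcal N}\big((1+C_0/n)^{I_j}-(1+C_0/n)^{I_i}\big)\Big]\le\frac Cn\sum_{i<k\le j}\langle k\rangle^{1-d+\delta}.\tag{15}$$

The last step is (14) with $\ell=1$. In the same way, $\mathbb EG=1$ and $\operatorname{Var}G\le\mathbb E[q^{-\mathcal N}-1]\le C(1-q)$.

By (13), $G\,\alpha_y\wedge T_0=\mathbb E_*[Z_m\,\alpha_x\wedge T_*]$. Integrate $f$, average over the environment, and apply Cauchy–Schwarz with $\|G-1\|_2\le CW^{-5}$ and $\|Z_m-1\|_2\le CW^{-1/4}$. This proves (12).

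*Step 3: the energy, scale by scale.* For real $F$ put

$$\mathcal E(F)=\int\tfrac i{2\pi}\partial F\wedge\bar\partial F\wedge T_0=-\int F\,dd^cF\wedge T_0 .$$

This is a nonnegative quadratic form. By (4), $\mathcal E(F_{uv})\le2A|u-v|^\kappa$ for all sites $u,v$.

Cut $(0,m]$ at the points $2^a$ and $m-2^a$ with $2^a\le m/2$. Each resulting interval $(i,j]$ has a dyadic scale $b$, with $j-i\le Cb$ and $\langle k\rangle\ge b/C$ on the interval. Each scale occurs boundedly often. For such an interval let $F=\mathbb E_\gamma[G_\gamma F_{\gamma(i)\gamma(j)}]$. By (4) and (13),

$$|F|\le CGb^\kappa,\qquad dd^cF\wedge T_0=\mathbb E_*[(Z_j-Z_i)\,\alpha_x\wedge T_*].$$

Hence $\mathcal E(F)\le CGb^\kappa\,\mathbb E_*|Z_j-Z_i|$. These functions $F$ add up to $GF_{xy}$, so the triangle inequality for $\sqrt{\mathcal E}$ yields

$$G\,\mathcal E(F_{xy})\le\Xi:=C\Big(\sum_{(i,j]}\big(b^\kappa\,\mathbb E_*|Z_j-Z_i|\big)^{1/2}\Big)^2.\tag{16}$$

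By (15), $b^\kappa\|Z_j-Z_i\|_2\le Cn^{-1/2}b^{(2\kappa+\delta+2-d)/2}$. The exponent is negative, so Minkowski's inequality gives $\|\Xi\|_2\le Cn^{-1/2}$.

*Step 4: environments with small $G$.* For dyadic $\ell\le L$, let $G^{(\ell)}$ and $\Xi^{(\ell)}$ be the averages of $G$ and $\Xi$ over the translations used in (14). Translating the endpoints changes $\sqrt{\mathcal E(F_{xy})}$ by at most $C\ell^{\kappa/2}$. Therefore

$$G^{(\ell)}\mathcal E(F_{xy})\le2\,\Xi^{(\ell)}+CG^{(\ell)}\ell^\kappa\mathbf 1_{\ell>1}.$$

Moreover, (14) gives $\operatorname{Var}G^{(\ell)}\le C(1-q)\ell^{2-d+\delta}$.

Use the first $\ell=\ell_0$ with $G^{(\ell)}\ge1/2$. If there is none, use $\mathcal E(F_{xy})\le CL^\kappa$. By Chebyshev's inequality, $\mathbb P(\ell_0>\ell)\le C(1-q)\ell^{2-d+\delta}$. Summing over dyadic $\ell$,

$$\mathbb E\,\mathcal E(F_{xy})\le Cn^{-1/2}\sum_\ell\mathbb P(\ell_0=\ell)^{1/2}+C(1-q)\sum_\ell\ell^{\kappa+2-d+\delta}\le CW^{-1/4}.\qquad∎$$

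### D. Proof of Proposition 3

Put $j=|\mathcal J|$ and add $j-2$ independent Gaussian rows at $x$. They cut out a plane in $V_{\mathcal J}$ that is uniformly distributed with respect to $h_x$. Let $\varrho$ be the oscillation of $F_{xy}$ on this plane. Diagonalizing $h_x$ and $h_y$ together, the integral of $\frac i{2\pi}\partial F_{xy}\wedge\bar\partial F_{xy}$ over the corresponding projective line is

$$\int_{\mathbb R}\Big(\frac{e^{u+\varrho}}{1+e^{u+\varrho}}-\frac{e^u}{1+e^u}\Big)^2du=\varrho\coth\frac\varrho2-2\ge c\min(\varrho^2,1).$$

So (8) and (11) give $\mathbb E\min(\varrho^2,1)\le CW^{-1/4}$.

Normalize $h_y$ so that its eigenvalues relative to $h_x$ on $V_{\mathcal J}$ range from $1-\Delta$ to $1$. The plane can be generated by two independent uniform $h_x$-unit vectors $\phi,\phi'$. Then $\min(\varrho,1)\ge|h_y(\phi)-h_y(\phi')|$. Given $V_{\mathcal J}$, the mean square of this difference is at least $\Delta^2/(j(j+1))$. Thus $\mathbb E\Delta^2\le CK^2W^{-1/4}$, and Markov's inequality finishes the proof. ∎

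## IV. The characteristic polynomial

Fix a site $o$ and a set $\mathcal K$ of $K$ indices at $o$. Write $V=V(z)=V_{\mathcal K}$, $V^k=V_{\mathcal K\cup\{k\}}$ and $V^{kl}=V_{\mathcal K\cup\{k,l\}}$.

We first describe a single row. Let $k\in\mathcal J$ with $K\le|\mathcal J|\le K+2$. Denote by $v,g,y$ the restrictions of $e_k,g_k,Y_k$ to $V_{\mathcal J}$, measured in the norm dual to $h_{[k]}$. Given $r_k$ and the other rows, $g$ is a standard Gaussian vector.

Write $g=g_\parallel v/|v|+g_\perp$, and put $\eta=\sqrt t\,|g_\perp|/|v|$ and $\sigma=\sqrt t\,g_\parallel/|v|$. Then

$$|y|^2=|v|^2\big(\eta^2+|r_k+\sigma|^2\big),\qquad \big|v|_{\ker y}\big|^2=\frac{t|g_\perp|^2}{\eta^2+|r_k+\sigma|^2}.\tag{17}$$

Call $g$ *typical* if $\big||g|^2-K\big|\le K^{3/4}$ and $|g_\parallel|\le\log W$. This fails with probability smaller than any power of $1/W$. For typical $g$,

$$|\sigma|\le\eta,\qquad|y|^2\ge tK/2,\qquad|r_k||v|\le3|y|.\tag{18}$$

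In the Ginibre case $|r_k||v|\le|z|\sqrt{AW}\to0$, so typical $g$ gives $|y|^2=(1+o(1))K$.

**Lemma 6.** *For every $\varepsilon>0$, $\mathbb P(|v|^2>W^\varepsilon)\to0$, uniformly in $k$ and $\mathcal J$.*

*Proof.* We have $\ker y=V_{\mathcal J\setminus\{k\}}$. By (4), the squared norms on this space of the coordinates at the site $[k]$ add up to at most $2AWK$. At least $W/2$ of these coordinates are exchangeable with $k$. So the second expression in (17) has mean at most $4AK$.

In the Ginibre case that expression equals $(1+o(1))|v|^2$ for typical $g$, which proves the claim. In the source case, let $g$ be typical and $|v|^2>W^\varepsilon$. Integration over $r_k$ then gives at least $c\varepsilon tK\log W$. Hence $\mathbb P(|v|^2>W^\varepsilon)\le C/(\varepsilon t\log W)\to0$. ∎

Unless stated otherwise, $\mathbb C^N$ now carries the inner product $h_o$. Rank deficiency of the rows outside $\mathcal K$ has codimension $K+1\ge2$. So almost surely $V(z)$ is a holomorphic family of $K$-planes on all of $\mathbb C$.

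Its *velocity* $M(z):V\to V^\perp$ sends $\psi(z)$ to the normal component of $\psi'(z)$, for any holomorphic section $\psi$. If $\Psi(z)\in\wedge^K\mathbb C^N$ is the Plücker vector of $V(z)$, formed from the maximal minors of these rows, then

$$\|M\|_2^2=\partial_z\partial_{\bar z}\log\|\Psi\|^2.\tag{19}$$

For matrices, $\|\cdot\|_2$ is the Hilbert–Schmidt norm and $\|\cdot\|$ the operator norm. We use the variable $\zeta=\sqrt{\rho N}(z-z_0)$.

**Proposition 7.** *Suppose that for every $R$, in probability,*

$$\int_{|\zeta|<R}\Big(\Big|\frac{\|M\|_2^2}{\rho N}-1\Big|+\frac{\|M\|^2}{\rho N}\Big)\,d^2\zeta\longrightarrow0.\tag{20}$$

*Then $\mathcal P(z_0,\rho)$ converges in law to $\mathrm{Gin}$.*

*Proof. Step 1: the family $V$ is nearly linear.* It suffices in this step to treat deterministic sequences satisfying (20). Let $Q=\|M\|_2^2/(\rho N)$. Since $Q\|\Psi\|^4=\|\Psi\wedge\partial_\zeta\Psi\|^2$ has a subharmonic logarithm, $\Delta_\zeta Q\ge-8Q^2$.

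The mean value inequality [25, Sec. 4.3] states that a nonnegative solution of this inequality, whose integral over a disc of radius $r$ is below an absolute constant, is at most $Cr^{-2}$ at the centre. Thus $Q$ is locally uniformly bounded.

The gradient of the orthogonal projection onto $V$ is therefore bounded in operator norm. By (20) it tends to zero in $L^4_{\rm loc}$. By Morrey's inequality, applied to matrix elements, the projection is asymptotically constant on every disc. So $V(z)$ is the graph of a holomorphic map $\Gamma(\zeta):V(z_0)\to V(z_0)^\perp$, with $\Gamma(0)=0$ and $\|\Gamma\|\to0$ locally uniformly.

It follows that $\|\Gamma'\|_2^2=(1+o(1))Q\to1$ in $L^1_{\rm loc}$. If $\Gamma'=\sum_j\Gamma_j\zeta^j$, this gives $\sum_j\|\Gamma_j\|_2^2R^{2j}/(j+1)\to1$ for every $R$. Comparing $R$ with $2R$, we conclude that, locally uniformly,

$$\|\Gamma(\zeta)-\zeta\Gamma_0\|_2\to0,\qquad\|\Gamma_0\|_2\to1,\qquad\|\Gamma_0\|\to0.\tag{21}$$

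*Step 2: the rows in $\mathcal K$ are nearly Gaussian.* We may assume $|D_a-z_0|\le W^{-1/4}$ for $a\in\mathcal K$. In the source case, the number of diagonal entries at $o$ that lie in this disc is binomial with mean of order $\sqrt W$. Forcing $K$ entries into the disc changes the law of the unordered entries by $O(KW^{-1/4})$ in total variation. The law of the spectrum depends only on the unordered entries, and $V(z)$ is unaffected.

In orthonormal bases, the eigenvalues in a given disc are the zeros of

$$\det\big(\mathbf g_1+\mathbf g_2\Gamma(\zeta)+E(\zeta)\big).$$

Here $\mathbf g_1,\mathbf g_2$ are standard Gaussian matrices independent of $(\Gamma,E)$. Row $a$ of $E$ is $t^{-1/2}r_a\,e_a\circ(1+\Gamma)$.

The law of $V(z)$ is invariant under unitary rotations of the coordinates in $\mathcal K$. So with probability $1-O(1/K)$, the sum $\sum_{a\in\mathcal K}\big|e_a|_V\big|^2$ is at most $K^3$ times its first term. By Lemma 6, the sum is at most $W^\varepsilon$ outside a set of $\zeta$ whose area tends to zero in probability. By (4) it is always at most $AKW$.

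The function $\log\sum_a|e_a\circ(1+\Gamma)|^2$ is subharmonic. The sub-mean value property therefore gives $\|E\|_2^2\le W^{-1/4}$ uniformly on discs, with probability tending to one.

Expanding in minors, which are orthogonal in $L^2$, we get

$$\mathbb E_{\mathbf g}\big|\det(\mathbf g_1+\mathbf g_2\Gamma+E)-\det(\mathbf g_1+\mathbf g_2\Gamma)\big|^2\le K!\,\det(1+\Gamma^*\Gamma)\,\big(e^{\|E\|_2^2}-1\big).$$

Also, $|\det\mathbf g_1|^2$ is a product of independent Gamma variables of shapes $1,\dots,K$. The reciprocal of the product of the last $K-1$ has mean $1/(K-1)!$. Hence $|\det \mathbf g_1|^2\ge K!/K^2$ with probability tending to one.

After division by $\det\mathbf g_1$, our determinant is thus $\det(1+\mathbf g_1^{-1}\mathbf g_2\Gamma)+o(1)$, locally uniformly in probability. Appendix B shows that under (21) these functions are tight, and that the zeros of every limit have the law $\mathrm{Gin}$. Hurwitz's theorem completes the proof. ∎

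## V. Relation between the eigenvalue density and the velocity

By (19), the mean of $\|M\|_2^2$ measures the density of eigenvalues. We show that a sum of incoherent contributions from single rows already accounts for this whole mean. Nothing is then left for rare events, and (20) follows.

### A. Random phases

For $k\notin\mathcal K$, let $u_k\in V^k\ominus V$ satisfy $Y_k(u_k)=1$. Differentiating the equations of $V(z)$ gives

$$M=\sum_{k\notin\mathcal K}c_k,\qquad c_k=u_k\otimes e_k|_V .$$

Put $w_k=\|c_k\|_2^2$, and use the notation of (17) on $V^k$. Call $k$ *regular* if $g$ is typical and $[k]$ agrees with $o$ on $V^k$. The quantity $w_k$ is unchanged when the metric is multiplied by a constant. So for regular $k$,

$$w_k=(1+o(1))\frac{\big|v|_V\big|^2}{|y|^2}=(1+o(1))\frac{\eta^2}{(\eta^2+|r_k+\sigma|^2)^2}.\tag{22}$$

We next separate a phase $\theta_k$ from each row.

- In the source case, $\theta_k$ is the phase of $r_k$, and $\mathcal F$ is the $\sigma$-field generated by all $|r_k|$ and $\bar\theta_kg_k$.
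- In the Ginibre case, $\theta_k$ is the phase of the diagonal entry of $Y_k$, and $\mathcal F$ is generated by all $\bar\theta_kY_k$.

In both cases the $\theta_k$ are independent given $\mathcal F$, and $\theta_kc_k$ is $\mathcal F$-measurable. Put $m_k=\mathbb E[\bar\theta_k|\mathcal F]$, and define the $\mathcal F$-measurable objects

$$\mathcal A=\{k:\ w_k\le W^{1/40},\ |y|^2\le tK\log W\},\qquad S=\sum_{\mathcal A}w_k,\qquad S'=\sum_{\mathcal A}(1-|m_k|^2)w_k.$$

Let $a_{kl}\in[0,1]$ be the absolute cosine of the angle between $u_k$ and $u_l$. Let $b_{kl}$ be the same quantity for $e_k|_V$ and $e_l|_V$.

**Lemma 8.**

$$\mathbb E\sum_{k,l\in\mathcal A}w_kw_l\,(a_{kl}^2+b_{kl}^2)\le o(1)\,(N^2+\mathbb ES^2).\tag{23}$$

*Proof.* For $k\neq l$, let $\nu$ be the unit normal to $V^k$ in $V^{kl}$ for the metric $h_{[k]}$. It does not depend on row $k$. Call the pair $(k,l)$ regular if both indices are regular, both sites agree with $o$ on $V^{kl}$, and $|g_k(\nu)|\le\log W$.

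By Proposition 3, a pair is irregular with probability $O(W^{-1/10})$. Since $w_kw_l\le W^{1/20}$ on $\mathcal A$, irregular and diagonal pairs contribute $o(N^2)$. Now fix $l\in\mathcal A$, and consider those $k\in\mathcal A$ for which $(k,l)$ is regular.

Let $\phi\in V$ be the unit vector dual to $e_l|_V$. By (18),

$$w_kb_{kl}^2=\|u_k\|^2|\phi_k|^2\le\frac{C|\phi_k|^2}{tK\,h_{[k]}(\phi)} .$$

By (4), the sum over $k$ is at most $CN/(tK)=o(N)$.

To estimate $a_{kl}$, work in the metric $h_{[k]}$. Let $\hat u_k$ and $\hat u_l$ be the unit normals to $V$ in $V^k$ and $V^l$. Then $\hat u_l=a\hat u_k+a'\nu$, where $|a'|\le1$ and $|a|=a_{kl}+O(W^{-1/20})$. Typicality, (18) and $|y|^2\le tK\log W$ give

$$|g_k(\hat u_k)|=\frac{|\langle g,y\rangle|}{|y|}\ge\frac{\sqrt t\,|g|^2}{|y|}-3\log W\ge\frac12\sqrt{\frac K{\log W}} .$$

On the other hand $Y_k(\hat u_l)=0$, which means $\sqrt t\,g_k(\hat u_l)=-r_k(\hat u_l)_k$. Consequently

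$$|a|^2\le\frac{C\log W}K\Big(\frac{|r_k|^2|(\hat u_l)_k|^2}t+\log^2W\Big).$$

By (18) and (22), $w_k|r_k|^2\le C$. The vector $\hat u_l$ is the same for all $k$ at a given site, so (4) applies again:

$$\sum_kw_ka_{kl}^2\le\frac{CN\log W}{tK}+o(S)=o(N+S).$$

Multiply both estimates by $w_l$ and sum over $l$. ∎

**Proposition 9.** *Suppose that, for all $z=z_0+O(N^{-1/2})$ and all $R$,*

$$\mathbb ES'\ge(1-o(1))\rho N,\qquad\mathbb ES^2\le(1+o(1))\rho^2N^2,\tag{24}$$

$$\int_{|\zeta|<R}\mathbb E\|M\|_2^2\,d^2\zeta\le(1+o(1))\,\pi R^2\rho N.\tag{25}$$

*Then (20) holds. Moreover, $\mathbb E\|M\|_2^2\ge\mathbb ES'$ holds without these assumptions.*

*Proof.* Put $M_1=\sum_{\mathcal A}(\bar\theta_k-m_k)\theta_kc_k$ and $M_2=M-M_1$. Given $\mathcal F$ and the phases outside $\mathcal A$, the operator $M_2$ is fixed and $M_1$ is a sum of independent centred terms. Hence

$$\mathbb E\big[\|M_1\|_2^2\,\big|\,\mathcal F\big]=S',\qquad\mathbb E\|M\|_2^2=\mathbb ES'+\mathbb E\|M_2\|_2^2 .$$

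Since $S'\le S$, Eq. (24) gives $S'/(\rho N)\to1$ in $L^2$. Then (25) gives $\int_{|\zeta|<R}\mathbb E\|M_2\|_2^2=o(N)$.

In the fourth moments of $M_1$ only paired indices survive, so

$$\operatorname{Var}\big(\|M_1\|_2^2\,\big|\,\mathcal F\big)+\mathbb E\big[\operatorname{Tr}(M_1^*M_1)^2\,\big|\,\mathcal F\big]\le C\sum_{k,l\in\mathcal A}w_kw_l(a_{kl}^2+b_{kl}^2).$$

By (23), the right side has mean $o(N^2)$. Thus $\|M_1\|_2^2/(\rho N)\to1$ and $\|M_1\|^2/N\to0$ in $L^2$, uniformly on discs. Together with the bound on $M_2$, this gives (20). ∎

### B. Dependence on the diagonal

We need one more identity. Let $\hat Y$ be $X-z$ with the rows in $\mathcal K$ replaced by Gaussian rows at $o$. For given $(r_k)_{k\notin\mathcal K}$, put $\Phi=\mathbb E\log|\det\hat Y|^2$. This function is plurisubharmonic in the $r_k$ and depends only on their moduli. It is therefore convex in the variables $\log|r_k|^2$.

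Let $\psi^k$ be the null vector of $\hat Y$ with row $k$ removed. Its direction is uniform in $V^k$. The variable $\Sigma_k=\sqrt t\,g_k(\psi^k)/\psi^k_k$ is circularly symmetric and does not involve $r_k$. As a function of row $k$, the determinant is proportional to $r_k+\Sigma_k$. Jensen's formula gives

$$\frac{\partial\Phi}{\partial\log|r_k|^2}=\mathbb P\big(|\Sigma_k|<|r_k|\ \big|\ D\big).\tag{26}$$

Being convex with partial derivatives everywhere, $\Phi$ is differentiable in these variables.

### C. Ginibre case

Let $\mu_x(\psi)=W^{-1}\sum_{[k]=x}|\psi_k|^2$, so that $\mu_x\le Ah_x$. Let $\psi$ be the null vector of the rows outside $\mathcal K$ together with $K-1$ Gaussian rows at $o$. Its direction is uniform in $V$. Appendix C proves

$$L^{-d}\sum_x\mathbb E\,\big|\mu_x(\psi)/h_x(\psi)-1\big|\longrightarrow0.\tag{27}$$

*Proof of (24).* Put $f_k=\big|e_k|_V\big|^2/K$, in the norm dual to $h_{[k]}$. By (4), the average of $f_k$ over a site $x$ is at most $A$. When $x$ agrees with $o$ on $V$, this average equals $(1+o(1))\,\mathbb E[\mu_x(\psi)/h_x(\psi)\,|\,V]$. So (27) and Proposition 3 give $N^{-1}\sum f_k\to1$ in $L^2$.

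The law of $V$ is invariant under unitary rotations at any site other than $o$. Hence $\mathbb Ef_k^2\le2A^2$ at these sites, and the site $o$ itself contributes $O(W)=o(N)$ to the sum.

For regular $k$, (22) reads $w_k=(1+o(1))f_k$. The irregular $k\in\mathcal A$ contribute $o(N)$ to $S$ in $L^2$. This proves the bound on $\mathbb ES^2$.

Given the modulus of the diagonal entry $Y_{kk}$, its phase has density proportional to $\exp(-2W\operatorname{Re}(\bar zY_{kk})/s_{[k][k]})$. Since $|Y_{kk}|$ is of order $W^{-1/2}$ and $\sqrt W|z|\to0$, we get $m_k\to0$ in probability. Each $k$ is regular and belongs to $\mathcal A$ with probability tending to one. Uniform integrability of the $f_k$ now gives the bound on $\mathbb ES'$.

*Proof of (25).* Averaging over the Gaussian rows at $o$ shows that $\Phi=\mathbb E\log\|\Psi(z)\|^2+\text{const}$. Here $r_k=-z$ for all $k$. So (19), Green's formula and (26) give, with the right sides evaluated at $|z|=r$,

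$$\frac1\pi\int_{|z|<r}\mathbb E\|M\|_2^2\,d^2z=\sum_{k\notin\mathcal K}\mathbb P(|\Sigma_k|<r)\le r^2\sum_{k\notin\mathcal K}\mathbb E\frac{|\psi^k_k|^2}{h_{[k]}(\psi^k)}.$$

Take $r=R/\sqrt N$. Fix $k$, and put $x=[k]$ and $f(\phi)=|\phi_k|^2/h_x(\phi)$. The law of $\psi^k$ is $\alpha_o\wedge T$, where

$$T=\alpha_o^{K-1}\wedge\prod_{l\notin\mathcal K\cup\{k\}}\omega_l .$$

By (9), $\alpha_x\wedge T\le(1+o(1))\,\omega_k\wedge T$, and $\omega_k\wedge T$ is the law of $\psi$.

Unitary invariance in the coordinates at $x$ outside $\mathcal K$ gives $\mathbb Ef(\psi)^2\le C$. For $x\neq o$ it also gives $\mathbb Ef(\psi)=\mathbb E[\mu_x(\psi)/h_x(\psi)]$. By (12), $\mathbb Ef(\psi^k)\le\mathbb Ef(\psi)+o(1)$. Summing over $k$ and using (27), the last sum is at most $(1+o(1))N$. This is (25).

Propositions 9 and 7 now prove Theorem 1. ∎

### D. Random source

*The width $\eta$ is small.* Multiply the Gaussian parts of the rows outside $\mathcal K$ by a complex parameter. The mean logarithm of the determinant is a radial subharmonic function of this parameter, so it is smallest at zero. This gives

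$$\Phi(r)\ge\sum_k\log|r_k|^2-CK\log W.$$

Hadamard's inequality gives $\Phi(r/\sqrt e)\le\sum_k\log(|r_k|^2/e+t)$. By convexity, the sum of the derivatives (26) is at least $\Phi(r)-\Phi(r/\sqrt e)$. Hence

$$\sum_k\mathbb P(|\Sigma_k|\ge|r_k|)\le N\,\mathbb E\log\big(1+et/|r_k|^2\big)+CK\log W=o(N).$$

The variables $\Sigma_k$ and $r_k$ are independent, and $p(z_0)>0$. It follows that $\Sigma_k\to0$ in probability for a uniformly chosen $k$.

When $[k]$ agrees with $o$ on $V^k$, the quantity $|\psi_k^k|^2/h_{[k]}(\psi^k)$ has conditional mean at most $2|v|^2/K$ given $V^k$. Also, $|g_k(\psi^k)|^2/h_{[k]}(\psi^k)$ is a standard exponential variable. So $\Sigma_k\to0$ forces $tK/|v|^2\to0$. Thus $\eta,\sigma\to0$ in probability.

The same holds on $V^{kl}$, where $|v|$ is larger. In the other direction, Lemma 6 gives $\eta\ge W^{-\varepsilon}$ with probability tending to one.

*Proof of (24).* Fix $B$, and consider the region $|r_k+\sigma|\le B\eta$. Outside an event of small probability that does not depend on $r_k$, on this region the index $k$ is regular and lies in $\mathcal A$. Also $m_k=o(1)$ there, because $r_k=o(1)$ and $p$ is continuous at $z_0$.

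Integrating (22) over this region gives $(1+o(1))\,\pi p(z_0)B^2/(1+B^2)$. Letting $B\to\infty$ proves the bound on $\mathbb ES'$.

For the second moment, let $\bar w_k$ be $\eta^2/(\eta^2+|r_k+\sigma|^2)^2$, evaluated on $V^{kl}$ instead of $V^k$. Restriction from $V^{kl}$ to $V^k$ multiplies the squared $h_o$-norm of $Y_k$ by $1-a_{kl}^2$. The norm of $e_k$ on $V$ is at most its norm on $V^l$. So for regular pairs $(1-a_{kl}^2)w_k\le(1+o(1))\bar w_k$, and likewise for $l$. Therefore

$$w_kw_l\le(1+o(1))\,\bar w_k\bar w_l+2a_{kl}^2w_kw_l .$$

Given $V^{kl}$, the variables $\bar w_k$ and $\bar w_l$ are independent. Their conditional means are at most $\pi\|p\|_\infty$, and tend to $\pi p(z_0)$ in probability for a uniformly chosen pair. Summing over pairs and using (23),

$$\mathbb ES^2\le(1+o(1))\rho^2N^2+o(1)\,\mathbb ES^2.$$

Since $S$ is bounded for each $N$, this completes (24).

*Proof of (25).* Put $p_N(z)=\mathbb E\|M(z)\|_2^2/(\pi N)$ for all $z\in\mathbb C$. The polynomial $\Psi$ has degree at most $N$, so (19) gives $\int p_N\le1$. We have just shown, through $\mathbb E\|M\|_2^2\ge\mathbb ES'$, that $\liminf p_N\ge p$ almost everywhere. Since $\int p=1$, it follows that $p_N\to p$ in $L^1$. Consequently

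$$\int d^2z_0\int_{|\zeta|<R}\big|p_N(z_0+\zeta/\sqrt N)-p(z_0)\big|\,d^2\zeta\to0 .$$

Every subsequence therefore has a further subsequence along which (25) holds for all $R$, at almost every $z_0$ with $p(z_0)>0$. Propositions 9 and 7 and dominated convergence prove Theorem 2. ∎

## VI. Conclusions

We have shown that in $d\ge3$ spatially local Gaussian noise produces Ginibre statistics in systems of any size. The dimension enters only in Lemma 5. Displacing a row across the scale $\ell$ changes the averaged law of the null vector by about $\ell^{1-d/2}$, while the relevant observable is at most of order $\ell^\kappa$. The resulting series converges when $\kappa<d/2-1$.

Several questions are left open. For $D=0$ our proof covers only the centre of the spectrum, and with a source it needs $t\to0$. Outside these regimes the row phases are no longer nearly uniform. Condition (1) excludes profiles of finite range, and exponential profiles in $d=3,4$. At fixed $W$ we obtain closeness to the Ginibre process rather than exact convergence. We have also not proved the Poisson statistics expected for $t\log W\ll1$.

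## Appendix A: Unpredictable bridges

We prove (14) by a version of the constructions in [20, 21]. Lift $y-x$ to $\mathbb Z^d$ with coordinates at most $L/2$ in absolute value. By symmetry, assume that the first coordinate is the largest in absolute value and equals $m>0$.

Let $U_{a,i}$ be independent and uniform in $\{0\}\times[0,1]^{d-1}$. Put

$$\varphi(j)=\sum_{a\ge1}a^{-2}\sum_iU_{a,i}\,\big(2^a-|j-i2^a|\big)_+ ,$$

keeping only the tent functions supported in $[0,m]$. Then $\varphi(0)=\varphi(m)=0$, and $\varphi$ has bounded increments.

Let $\gamma(j)$ be the coordinatewise integer part of $x+j(y-x)/m+\varphi(j)$. Join $\gamma(j-1)$ to $\gamma(j)$ by a shortest path within the hyperplane of $\gamma(j-1)$, followed by one step in the first direction. The resulting path is self-avoiding and has the structure required in Section III.

Condition on the second path $\gamma'$ and on the relative translation $u$. Call $j$ *close* if $|\gamma(j)-\gamma'(j)-u|\le C$. If the pieces numbered $j+1$ share a tail, then $j$ is close.

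Let $j'<j<m$ and $b=\min(j-j',m-j)$. If $b\ge4$, choose $a$ with $2^{a+1}\le b<2^{a+2}$. The level-$a$ tent centred nearest to $j$ is supported in $(j',m)$ and has height at least $2^{a-1}$ at $j$. Its coefficient does not affect $\gamma(0),\dots,\gamma(j')$. It spreads $\varphi(j)$ uniformly over a cube of side between $a^{-2}2^{a-1}$ and $L$. Thus, for any small $\delta'>0$ and all $b\ge1$,

$$\mathbb P\big(j\text{ close}\ \big|\ \gamma(0),\dots,\gamma(j')\big)\le Cb^{1-d+\delta'}.$$

The sum of this bound over $j$ is bounded, because $d\ge3$. The expected number of increasing $k$-tuples of close times is therefore at most $C^k$. So $\mathcal N$ has a bounded exponential moment.

Taking $j'=0$ bounds the probability of the event in (14) by $C\langle j\rangle^{1-d+\delta'}$. The random translation alone bounds it by $C\ell^{1-d}$. Hölder's inequality gives (14) for $\lambda$ close enough to one.

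## Appendix B: A Gaussian determinant

Let $\Gamma$ be deterministic and satisfy (21), and put $F(\zeta)=\det(1+\mathbf g_1^{-1}\mathbf g_2\Gamma(\zeta))$. We truncate an expansion in principal minors, a device also used in [26].

Write $\mathbf g_1=K^{-1/2}U\operatorname{diag}(\nu_a)\,Q^*$, where $\nu_1\le\nu_2\le\cdots$ and $U,Q$ are independent Haar unitaries, independent of the $\nu_a$. With $B(\zeta)=\sqrt K\,U^*\mathbf g_2\Gamma(\zeta)Q$,

$$F(\zeta)=\sum_I\det B(\zeta)_{II}\prod_{a\in I}\nu_a^{-1}.$$

Given the $\nu_a$, the terms are orthogonal, because the rows of $U^*\mathbf g_2$ have independent uniform phases. For $|I|=j$,

$$\mathbb E|\det B_{II}|^2=j!\,K^j\binom Kj^{-1}\operatorname{Tr}\wedge^j(\Gamma^*\Gamma)\le\big(j\|\Gamma\|_2^2\big)^j.$$

Next we bound the $\nu_a$ from below. Delete $l\ge1$ columns of $\mathbf g_1$. The inverse Gram matrix of the remaining columns has mean trace $(K-l)/l$. By interlacing, $\mathbb E\sum_{a>l}\nu_a^{-2}\le1/l$. In addition, $\nu_1^2$ is a standard exponential variable [27]. Summing over dyadic $l$ with weights $\sqrt l$, we find a tight random variable $C_*$ with $\nu_a^{-2}\le C_*a^{-3/2}$ for all $a$.

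Since $\prod_{a\in I}a\ge j!$ and $\sum_a a^{-5/4}<\infty$,

$$\sum_{|I|=j}\prod_{a\in I}a^{-3/2}\le C^j(j!)^{-5/4}.$$

So the series of second moments converges. The terms with $I\not\subset\{1,\dots,l\}$ are therefore negligible as $l\to\infty$, in probability, locally uniformly in $\zeta$ and uniformly in large $K$.

Now fix $l$. By (21), the $l\times l$ corner of $KQ^*\Gamma_0^*\Gamma_0Q$ tends to the identity in probability. Indeed, its mean is $\|\Gamma_0\|_2^2$ times the identity, and its entries have variance $O(\|\Gamma_0^*\Gamma_0\|_2^2)\to0$. The corner of $B(\zeta)$ thus converges in law to $\zeta$ times a standard Gaussian matrix, independent of the $\nu_a$.

It follows that $F$ is tight and that its subsequential limits do not depend on $\Gamma$. No limit vanishes identically, since $F(0)=1$.

We may therefore choose $\Gamma(\zeta)=\zeta K^{-1/2}\,\mathrm{Id}$. The zeros are then $\sqrt K$ times the points of the spherical ensemble. By [28], that ensemble is determinantal with kernel

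$$\frac K\pi\,\frac{(1+z\bar z')^{K-1}}{\big((1+|z|^2)(1+|z'|^2)\big)^{(K+1)/2}} .$$

After rescaling, this kernel converges locally uniformly to the Ginibre kernel.

## Appendix C: Proof of Eq. (27)

Let $\chi(u)=e^u-1-u$, so that $\chi\ge0$ and $\chi(u)\ge|u|-1$. Since $h_x=\sum_ys_{xy}\mu_y$ and $s$ is doubly stochastic,

$$\mathcal I:=\sum_x\log\frac{h_x}{\mu_x}=\sum_{x,y}s_{xy}\,\chi\Big(\log\frac{\mu_y}{h_x}\Big).$$

By (1), this implies

$$\sum_x\chi\Big(\log\frac{\mu_x}{h_x}\Big)\le A\mathcal I,\qquad\mathcal I\ge c\sum_{|x-y|=1}|\log\mu_x-\log\mu_y|-CL^d.$$

As $\mu_x/h_x\le A$, it suffices to show that $\mathcal I/L^d\to0$ in probability.

At the cost of a factor $W$, assume that a given index $j$ carries the largest coordinate of $\psi$ at $o$. Use the chart $\psi_j=1$, in which $1/W\le\mu_o\le1$.

By (8) and (9), the law of $\psi$ is at most $e^{o(N)}\prod_{k\ne j}\alpha_{[k]}$. In the chart, $\alpha_x$ is at most the constant form $dd^ch_x$ divided by $h_x(\psi)$. The Lebesgue density of $\psi$ is therefore at most

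$$e^{o(N)}\,\operatorname{per}\big(s_{[k][l]}/W\big)_{k,l\ne j}\ \prod_{k\ne j}\frac1{\pi h_{[k]}(\psi)}.$$

The permanent is the probability that the rows, each choosing a column independently according to the profile, choose distinct columns other than $j$. Conditioning on the chosen sites bounds it by $(W!/W^W)^{L^d}$.

Passing to polar coordinates at each site cancels this factor up to $W^{L^d}$. The density of $(\log\mu_x)_x$ is thus at most

$$e^{o(N)}W^{L^d}e^{-W\mathcal I}\,h_o/\mu_o .$$

Finally, $h_o/\mu_o\le e^{1+A\mathcal I}$. Integration along a spanning tree gives $\int e^{-\mathcal I}\prod_x d\log\mu_x\le C^{L^d}\log W$ on our region. Hence

$$\mathbb P(\mathcal I>\varepsilon L^d)\le e^{o(N)}(CW)^{L^d+2}\,e^{-(W-A-1)\varepsilon L^d}\longrightarrow0 .$$

## References

1. F. J. Dyson, J. Math. Phys. 3, 1191 (1962).
2. P. Bourgade and G. Dubach, Probab. Theory Relat. Fields 177, 397 (2020).
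3. J. Grela and P. Warchoł, *Full Dysonian dynamics of the complex Ginibre ensemble*, arXiv:1804.09740.
4. J. T. Chalker and B. Mehlig, Phys. Rev. Lett. 81, 3367 (1998).
5. J. Ginibre, J. Math. Phys. 6, 440 (1965).
6. A. Maltsev and M. Osman, arXiv:2310.11429.
7. L. Zhang, arXiv:2403.16120.
8. I. Afanasiev, M. Shcherbina and T. Shcherbina, arXiv:2405.00617.
9. M. Shcherbina and T. Shcherbina, arXiv:2510.04255.
10. Y. Han, *Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices*, arXiv:2612.04018.
11. Y. Huang and B. I. Shklovskii, Phys. Rev. B 101, 014204 (2020).
12. X. Luo, T. Ohtsuki and R. Shindou, Phys. Rev. Lett. 126, 090402 (2021).
13. S. Dubova, F. Yang, H.-T. Yau and J. Yin, *Delocalization of non-mean-field random matrices in dimensions $d\ge3$*, preprint (2025).
14. OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint (2026).
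15. F. Yang and J. Yin, arXiv:2612.36895.
16. A. Edelman and E. Kostlan, Bull. Amer. Math. Soc. 32, 1 (1995).
17. B. Shiffman and S. Zelditch, Commun. Math. Phys. 200, 661 (1999).
18. Y. V. Fyodorov, arXiv:2506.21058.
19. Y. Peres and A. Sly, *Rigidity and tolerance for perturbed lattices*, arXiv:1409.4490.
20. I. Benjamini, R. Pemantle and Y. Peres, Ann. Probab. 26, 1198 (1998).
21. O. Häggström and E. Mossel, Ann. Probab. 26, 1212 (1998).
22. E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, Math. Stat. Learn. 1, 227 (2018).
23. C. Garban and T. Spencer, J. Math. Phys. 63, 093302 (2022).
24. G. De Tomasi and I. M. Khaymovich, arXiv:2204.00669.
25. D. McDuff and D. Salamon, *$J$-holomorphic Curves and Symplectic Topology*, 2nd ed. (AMS, 2012).
26. C. Bordenave, D. Chafaï and D. García-Zelada, Probab. Theory Relat. Fields 182, 1163 (2022).
27. A. Edelman, SIAM J. Matrix Anal. Appl. 9, 543 (1988).
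28. M. Krishnapur, Ann. Probab. 37, 314 (2009).
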